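\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,bm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\sq}[1]{\widetilde{#1}}

\title{From paraboloid extension to spherical maximal functions on product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the maximal average $\mc M$ over all ellipsoids obtained from the unit sphere of $\R^n=\R^{n_1}\times\dots\times\R^{n_k}$ by dilating each factor independently. The case $k=1$ is Stein's spherical maximal function. The case $k=n$ is the strong spherical maximal function, whose sharp range was found this year.

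We determine the exact range of boundedness on $(\R^m)^k$ for all $m,k\geq2$. It is
\[
p>1+\frac1{n-k+\beta(m,k)},
\]
where $\beta(m,2)=\frac12$, and for $k\geq3$ the number $\beta(m,k)$ is $\lceil\frac k{m+1}\rceil$, lowered by $\frac12$ when $k\equiv1\pmod{m+1}$. In particular, the Knapp example, which is sharp for $k=1$ and $k=n$, gives the wrong exponent in general. We also find the exact range for factors of unequal dimensions, provided these are at least $\max\{2,k-1\}$.

The starting point is the identity of Borges, Ou and Pasquariello between squared distances and the Fourier extension operator of the paraboloid. We combine it with a sampling argument and a uniform sublevel set estimate for systems of convex quadrics.
\end{abstract}

\maketitle

\section{Introduction and main results}

A basic question in differentiation theory is how singular a family of averages can be if it is still to control every $L^p$ function. The model answer is the spherical maximal theorem of Stein \cite{Ste76} ($n\geq3$) and Bourgain \cite{Bou86} ($n=2$). If $\sigma$ is normalized surface measure on $S^{n-1}$, then
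\[
\sup_{t>0}\Bigl|\int f(x-ty)\,d\sigma(y)\Bigr|
\]
is bounded on $L^p(\R^n)$ exactly when $p>\frac n{n-1}$.

Dilating each of the $n$ coordinates separately gives the strong spherical maximal function, which has been studied intensively in the last few years. For $n\geq3$, J.~Lee, S.~Lee and S.~Oh \cite{LLO25} proved boundedness for $p>\frac{2(n+1)}{n-1}$. Hickman and Zahl \cite{HZ25} lowered this to $p>2$ and conjectured that the true range is
\[
p>\frac{n+1}{n-1}.
\]
Their theorem settles $n=3$, and we refer to \cite{HZ25,CCGSYZ26} for the plane. The remaining dimensions were settled very recently by Chen \cite{Che26} and, independently, by J.~B.~Lee, S.~Lee and J.~Oh \cite{LLO26}.

These two theorems are the extreme cases of the spherical maximal problem on product spaces. Write
\[
\R^n=\R^{n_1}\times\dots\times\R^{n_k},\qquad n_1\leq\dots\leq n_k,
\]
and let $t\circ y=(t_1y_1,\dots,t_ky_k)$ for $t\in\R^k$ and $y_i\in\R^{n_i}$. For $f\in C_c(\R^n)$, define
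\begin{equation}\label{def:M}
\mc A_tf(x)=\int_{S^{n-1}}f(x-t\circ y)\,d\sigma(y),\qquad
\mc Mf(x)=\sup_{t\in(0,\infty)^k}|\mc A_tf(x)|.
\end{equation}
For which $p$ is $\mc M$ bounded on $L^p(\R^n)$?

Multiparameter maximal operators of this kind go back to Ricci and Stein \cite{RS92}, who treated lacunary dilations. Continuous dilations were studied through Fourier decay by Cho \cite{Cho94} and Heo \cite{Heo16}; see also \cite{MR98}. For \eqref{def:M} with $n\geq k+2$, Fourier decay and Sobolev embedding in $t$ give the sufficient condition $p>1+\frac1{n-k}$. In the other direction, $k$ parameters allow one to make an ellipsoid with given center tangent to a fixed $(k-1)$-plane at a fixed point. This is the Knapp example, and it gives the necessary condition
\begin{equation}\label{eq:knapp}
p>1+\frac1{n-k+\frac{k-1}2}.
\end{equation}
By the results above, \eqref{eq:knapp} is the exact range for $k=1$ and for $k=n$. We are not aware of a sharp result for any decomposition with $1<k<n$.

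It is natural to guess that \eqref{eq:knapp} is always the answer. This guess is false. For $m\geq2$ and $k\geq1$, set
\[
\beta(m,k):=
\begin{cases}
\frac{k-1}2,&k\leq2,\\[2pt]
\lceil\frac k{m+1}\rceil-\frac12,&k\geq3\text{ and }k\equiv1\pmod{m+1},\\[2pt]
\lceil\frac k{m+1}\rceil,&\text{otherwise}.
\end{cases}
\]
For factors of equal dimension, our result is as follows.

\begin{theorem}\label{thm:simple}
Let $m,k\geq2$ and $\R^n=(\R^m)^k$. Then $\mc M$ is bounded on $L^p(\R^n)$ if and only if
\[
p>1+\frac1{n-k+\beta(m,k)}.
\]
\end{theorem}

\begin{remark}
Together with the known cases $k=1$ and $m=1$, this solves the problem on $(\R^m)^k$ for all $m$ and $k$. The range is strictly smaller than \eqref{eq:knapp} precisely when $m\geq3$ and $k\geq4$, or $m=2$ and $k\geq6$.

The new obstruction is easy to describe when $k=m+1$. Suppose that the origin lies inside the simplex with vertices $x_1,\dots,x_{m+1}\in\R^m$, and let $a_i$ be its barycentric coordinates. Then
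\[
\sum_ia_i|z-x_i|^2=|z|^2+\sum_ia_i|x_i|^2\qquad\text{for all }z\in\R^m.
\]
Hence the fixed sphere $\{(z,\dots,z):|z|=1\}$ lies in an admissible ellipsoid centered at $x$, for an open set of centers $x$.
\end{remark}

Theorem \ref{thm:simple} is a special case of our main theorem, which allows factors of different dimensions.

\begin{atheorem}\label{thm:main}
Let $k\geq2$ and $2\leq n_1\leq\dots\leq n_k$.
\begin{enumerate}
\item $\mc M$ is bounded on $L^p(\R^n)$ if $\displaystyle p>1+\frac1{n-k+\beta(n_{k-1},k)}$.
\item $\mc M$ is unbounded on $L^p(\R^n)$ if $\displaystyle 1\leq p\leq1+\frac1{n-k+\beta(n_1,k)}$.
\end{enumerate}
\end{atheorem}

Since $\beta(m,k)=1$ for $3\leq k\leq m+1$, the two thresholds agree as soon as the factors are large compared with their number. This covers all two-parameter and three-parameter cases of the theorem.

\begin{corollary}
If $k=2$ and $n_1\geq2$, then $\mc M$ is bounded on $L^p(\R^n)$ if and only if $p>\frac{2n-1}{2n-3}$. If $k\geq3$ and $n_1\geq k-1$, then $\mc M$ is bounded on $L^p(\R^n)$ if and only if $p>\frac{n-k+2}{n-k+1}$.
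\end{corollary}

We leave open the exact exponent for those unequal factors for which the two thresholds in Theorem \ref{thm:main} differ. We also do not treat decompositions that mix lines with larger factors.

\subsection{Ideas of the proof}

Our starting point is the work of Borges, Ou and Pasquariello \cite{BOP26} on pinned $k$-stars, which develops an observation of \cite{IPPS22}. Squared distances become linear after lifting to a paraboloid. Their joint Fourier transform is therefore the extension operator \emph{of the function itself}, restricted to a linear subspace determined by the pins \cite[Section 2]{BOP26}. We apply this in each factor. The center $x$ then determines a $k$-plane in $\R^{n+k}$, and choosing an ellipsoid amounts to choosing a line in that plane.

In \cite{BOP26} the identity is followed by the weighted $L^2$ estimate of Du and Zhang \cite{DZ19}. Chen's proof for $k=n$ also rests on an $L^2$ estimate for quadratic phases. For larger factors such estimates are tied to the Schr\"odinger maximal function, whose exponent $\frac m{2(m+1)}$ is dictated by Bourgain's arithmetic example \cite{Bou16}. We work instead with $p$ close to $1$, and we use no restriction theorem.

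Suppose that an ellipsoid meets a set $F$ in a large subset. A sampling argument shows that many $k$-tuples of points of $F$ determine the ellipsoid, as far as most of that subset is concerned. Once such a tuple is fixed, the unknown line is confined to a fixed convex body in $\R^{n+k}$. On this body we can apply Plancherel's theorem, as \cite{BOP26} does on a subspace. What remains is to bound the measure of the set where $k$ convex quadrics are simultaneously small. This is where $\beta(m,k)$ appears.

The sampling step is in the spirit of Clarkson and Shor \cite{CS89}. For $k=2$ we replace it by a broad--narrow argument as in Bourgain and Guth \cite{BG11}. The passage to all scales is the bootstrap of Nagel, Stein and Wainger \cite{NSW78}.

\subsection{Notation}

\begin{enumerate}
\item Except in Section \ref{sec:sharp}, we write $m=n_{k-1}$ and
\[
\beta=\beta(m,k),\qquad\kappa=n-k+1+\beta,\qquad p_c=\frac\kappa{\kappa-1}.
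\]
Thus $p_c$ is the threshold in Theorem \ref{thm:main}(1). Note that $n\geq2k$ and $p_c<2$.
\item For $x,y\in\R^n$, we put $v_x(y)=(|y_1-x_1|^2,\dots,|y_k-x_k|^2)\in\R^k$.
\item The lift of $y$ is $\sq y=(y,v_0(y))\in\R^{n+k}$. The extension operator of the product of paraboloids is
\[
\mc Ef(\zeta)=\int f(y)e^{2\pi i\zeta\cdot\sq y}\,dy,\qquad\zeta\in\R^{n+k}.
\]
\item $P_x:\R^{n+k}\to\R^k$ is the linear map $P_x(y,v)=(v_i-2x_i\cdot y_i)_{i=1}^k$. Its transpose is $\zeta(x,s):=P_x^Ts=(-2s\circ x,s)$.
\item A \emph{body} is a solid ellipsoid $\Theta$ centered at the origin, and $\Theta^*$ is its polar. For a body $\Theta\subset\R^{n+k}$, we set
\[
V(\Theta)=\sup_{z\in\R^{n+k}}\bigl|\{y\in B^n(0,1):\sq y\in z+\Theta\}\bigr|.
\]
\item Implicit constants may depend on the dimensions, on $p$, and on a small parameter $\epsilon>0$. The constant $C$ in $R^{C\epsilon}$ depends only on the dimensions.
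\end{enumerate}

\subsection*{Organization of the paper}
Section \ref{sec:reduction} expresses the averages through $\mc E$. Section \ref{sec:sublevel} contains the sublevel set estimate. In Section \ref{sec:proof} we prove the estimate at a single scale and deduce Theorem \ref{thm:main}(1). The examples for Theorem \ref{thm:main}(2) are in Section \ref{sec:sharp}. Appendix \ref{app:two} supplies the argument for $k=2$, and Appendix \ref{app:scales} passes from one scale to all scales.

\section{Reduction to Estimates for the Paraboloid Extension Operator}\label{sec:reduction}

Let $\phi_0$ be an even Schwartz function on $\R$ such that $\widehat{\phi_0}$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Define $\phi$ by $\widehat\phi(\lambda)=\widehat{\phi_0}(\lambda)-\widehat{\phi_0}(2\lambda)$, so that $\widehat\phi$ is supported in $\frac12\leq|\lambda|\leq2$. For $R\geq2$, we consider
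\[
T_af(x)=\int f(y)\,\phi\bigl(R(a\cdot v_x(y)-1)\bigr)\,dy,\qquad
Tf(x)=\sup_{a\in[1/4,1]^k}|T_af(x)|.
\]
The operator $R\,T$ is the part of $\mc M$ with $t\in[1,2]^k$ and frequency $R$, where $a_i=t_i^{-2}$. Our goal is the following estimate.

\begin{theorem}\label{thm:single}
For $p_c<p<2$ there is $\epsilon_p>0$ such that
\[
\|Tf\|_{L^p(B^n(0,5))}\lesssim R^{-1-\epsilon_p}\|f\|_{L^p}
\]
for all $R\geq2$ and all $f$ supported in $B^n(0,1)$.
\end{theorem}

In its proof, $f$ is always supported in $B^n(0,1)$ and $x\in B^n(0,5)$. We fix a small $\epsilon>0$, assume that $R$ is large in terms of $\epsilon$, and put
\[
\delta=R^{\epsilon-1},\qquad\Sigma_R=\{s\in\R^k:R/10\leq|s_i|\leq3R\text{ for all }i\}.
\]

Expanding the squares gives $v_x(y)=P_x\sq y+v_0(x)$. This yields the product form of the identity in \cite{BOP26}:
\begin{equation}\label{eq:identity}
\int f(y)e^{2\pi is\cdot v_x(y)}\,dy=e^{2\pi is\cdot v_0(x)}\,\mc Ef(\zeta(x,s)).
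\end{equation}
On $\R^n\times\Sigma_R$ the map $(x,s)\mapsto\zeta(x,s)$ is injective, and
\begin{equation}\label{eq:jacobian}
d\zeta=\prod_i|2s_i|^{n_i}\,dx\,ds\approx R^n\,dx\,ds.
\end{equation}

Fix $\eta\in C_c^\infty(\R^k)$ with $0\leq\eta\leq1$ and $\eta=1$ on $B(0,C_0)$, where $C_0$ is a large dimensional constant. For a body $\mc V=\Lambda(B^k(0,1))$ with $\Lambda$ positive definite, let $\eta_{\mc V}=\eta\circ\Lambda^{-1}$. The next lemma says that localizing $v_x(y)$ to a translate of $\mc V$ spreads the line $\R a$ by the polar of $\mc V$.

\begin{lemma}\label{lem:pointwise}
Let $\mc V\supset B^k(0,\delta)$ be a body, $v^0\in\R^k$, $a\in[\frac14,1]^k$, and $h=\sup_{v\in\mc V}a\cdot v$. Then
\begin{multline*}
\Bigl|\int f(y)\,\phi\bigl(R(a\cdot v_x(y)-1)\bigr)\,\eta_{\mc V}(v_x(y)-v^0)\,dy\Bigr|^2\\
\lesssim\frac{|\mc V|}{Rh}\int_{\Sigma_R\cap\,3Rh\mc V^*}|\mc Ef(\zeta(x,s))|^2\,ds+R^{-10n}\|f\|_{L^1}^2.
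\end{multline*}
\end{lemma}

\begin{proof}
By Fourier inversion and \eqref{eq:identity}, the integral on the left is at most
\[
\iint|\widehat\phi(\lambda)|\,|\widehat{\eta_{\mc V}}(s')|\,|\mc Ef(\zeta(x,\lambda Ra+s'))|\,ds'\,d\lambda
\]
in absolute value. Here $\widehat{\eta_{\mc V}}(s')=\det\Lambda\cdot\widehat\eta(\Lambda s')$, so the region $|\Lambda s'|>R^{\epsilon/2}$ contributes $O(R^{-5n}\|f\|_{L^1})$.

In the remaining region, $|s'|\leq R^{\epsilon/2}/\delta=R^{1-\epsilon/2}$, and therefore $s=\lambda Ra+s'\in\Sigma_R$. Since $|\Lambda a|=h\geq\delta/4$, we also have $|\Lambda s|\leq2Rh+R^{\epsilon/2}\leq3Rh$, that is, $s\in3Rh\mc V^*$. The weight
\[
W(s)=\int|\widehat\phi(\lambda)|\,|\widehat{\eta_{\mc V}}(s-\lambda Ra)|\,d\lambda
\]
satisfies $\|W\|_{L^1}\lesssim1$ and $\|W\|_{L^\infty}\lesssim|\mc V|/(Rh)$. The lemma follows from Cauchy--Schwarz.
\end{proof}

A first consequence is the estimate that Sobolev embedding would give.

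\begin{corollary}\label{cor:L2}
If $f$ is supported in a cube of side $\rho\in[\delta,2]$, then
\[
\|Tf\|_{L^2(B^n(0,5))}^2\lesssim(\rho R)^{k-1}R^{-n}\|f\|_{L^2}^2.
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:pointwise} with $\mc V=B^k(0,\rho)$ and with $v^0$ the value of $v_x$ at a point of $\operatorname{supp}f$. Then $h\approx\rho$, and the cutoff equals $1$ on $\operatorname{supp}f$. Integrate in $x$ using \eqref{eq:jacobian}. It remains to note that $\int_{|\zeta|\lesssim R}|\mc Ef|^2\lesssim R^k\|f\|_{L^2}^2$, by Plancherel's theorem in the first $n$ variables.
\end{proof}

To improve on this, we will use Plancherel's theorem on a smaller body.

\begin{lemma}\label{lem:plancherel}
For every body $\Theta\subset\R^{n+k}$,
\[
\int_{\Theta^*}|\mc Ef(\zeta)|^2\,d\zeta\lesssim\frac{V(\Theta)}{|\Theta|}\|f\|_{L^2}^2.
\]
\end{lemma}

\begin{proof}
Let $g(z)=\int f(y)1_{\Theta/10}(z-\sq y)\,dy$. On $\Theta^*$ we have $|\widehat g(-\zeta)|\gtrsim|\Theta|\,|\mc Ef(\zeta)|$. By Cauchy--Schwarz, $\|g\|_{L^2}^2\leq V(\Theta)\,|\Theta|\,\|f\|_{L^2}^2$.
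\end{proof}

\section{Facts About Sublevel Sets}\label{sec:sublevel}

In this section we bound $V(\Theta)$ for the bodies that will arise in Section \ref{sec:proof}. Let $j\geq1$ and $0<\delta\leq\frac12$. Let $Y_1,\dots,Y_j:\R^j\to\R^m$ be affine maps, and let $Z$ be an affine map from $\R^j$ to any Euclidean space. Write
\[
\bm Y=(Y_1,\dots,Y_j,Z),\qquad Q_i(v)=|Y_i(v)|^2-v_i.
\]
For $c\leq1$, consider
\begin{equation}\label{def:S}
S=\bigl\{v\in\R^j:\ |Q_i(v)|\leq\delta\text{ for }1\leq i\leq j,\ \ \bigl||\bm Y(v)|^2-c\bigr|\leq\delta\bigr\}.
\end{equation}
On $S$ we have $|\bm Y|^2\leq2$ and $|v_i|\leq2$. Let $\mathsf S_j(\delta)$ be the supremum of $|S|$ over \emph{all} such maps and all $c\leq1$, and put $\mathsf S_0(\delta)=1$.

For $C\geq1$, dividing $v$ by $C$ and $\bm Y$ by $\sqrt C$ shows that a set of the form \eqref{def:S} with tolerance $C\delta$ and with $c\leq C$ has measure at most $C^j\mathsf S_j(\delta)$. We use this without further comment.

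\begin{theorem}\label{thm:sublevel}
For $m\geq2$, $j\geq1$ and $\epsilon>0$, we have $\mathsf S_j(\delta)\lesssim\delta^{\beta(m,j+1)-\epsilon}$.
\end{theorem}

The proof requires three lemmas. The first is a recursion, which uses only the convexity of the $Q_i$.

\begin{lemma}\label{lem:recursion}
For $j\geq1$,
\[
\mathsf S_j(\delta)\lesssim\max_{1\leq d\leq\min\{j,m+1\}}\delta^{\min\{1,d/2\}}\,\mathsf S_{j-d}(\delta).
\]
\end{lemma}

\begin{proof}
Assume that $S\neq\emptyset$. It is contained in the compact convex set
\[
\Omega=\{v:Q_i(v)\leq\delta,\ |v_i|\leq2,\ |Y_i(v)|\leq2\text{ for all }i\}.
\]
Let $\mu_i=\max\{\delta,\max_\Omega|Q_i|\}\leq6$, and relabel so that $\mu_1$ is the largest of these numbers. For $v,v'\in\Omega$,
\[
\tfrac12|Y_i(v)-Y_i(v')|^2=Q_i(v)+Q_i(v')-2Q_i\bigl(\tfrac{v+v'}2\bigr)\leq4\mu_i.
\]
Hence $|v_i-v_i'|\leq4|Y_i(v)-Y_i(v')|+2\mu_i\lesssim\mu_i^{1/2}$. So $\Omega$ has bounded diameter in the coordinates $w_i=v_i/\mu_i^{1/2}$, which we now use.

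Let $U$ be the space of directions along which both $Y_1$ and $v_1$ are constant. Its codimension $d$ satisfies $1\leq d\leq\min\{j,m+1\}$. Let $\pi$ be the orthogonal projection onto $U^\perp$. Then $Q_1$ descends to a convex function on $U^\perp$, and we claim that
\begin{equation}\label{eq:shell}
|\pi(S)|\lesssim\delta/\mu_1.
\end{equation}
This is trivial if $\mu_1\leq4\delta$. Otherwise $Q_1=-\mu_1$ at some point of $\pi(\Omega)$. Contract $\pi(\Omega)$ towards that point by the factor $1-3\delta/\mu_1$. By convexity, $Q_1<-\delta$ on the contracted set, so this set misses $\pi(S)$. This proves \eqref{eq:shell}.

By the Cauchy--Binet formula, there is $J\subset\{1,\dots,j\}$ with $|J|=j-d$ such that the coordinate projection $U\to\R^J$ has Jacobian $\gtrsim1$. Thus $(v_i)_{i\in J}$ are affine coordinates on each translate of $U$. On such a translate, discard the conditions on $Q_i$ for $i\notin J$, and append the corresponding $Y_i$ to $Z$. The result is a set of the form \eqref{def:S} in $j-d$ variables. By Fubini's theorem, returning to the coordinates $v$,
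\[
|S|\lesssim\frac\delta{\mu_1}\prod_{i\notin J}\mu_i^{1/2}\cdot\mathsf S_{j-d}(\delta)\leq\delta\,\mu_1^{d/2-1}\,\mathsf S_{j-d}(\delta).
\]
Since $\delta\leq\mu_1\leq6$, the lemma follows.
\end{proof}

For $j=m+1$ and $j=m+2$, the recursion falls short by $\delta^{1/2}$. To recover this factor we use that $|\bm Y|^2$ is definite.

Let $G(u)=\langle Hu,u\rangle+b\cdot u+\text{const}$ be a real quadratic polynomial on $\R^j$. Fix an orthonormal eigenbasis of the symmetric matrix $H$, with eigenvalues $\alpha_1\geq\dots\geq\alpha_j$, and let $b^{(l)}$ be the coordinates of $b$ in this basis. Define
\[
w_l(\lambda)=|\alpha_l-\lambda|+|b^{(l)}|,\qquad\lambda\in\R.
\]

\begin{lemma}\label{lem:pencil}
Let $j\geq4$ and $0<\omega_0,\gamma\lesssim1$. Suppose that, for every $\lambda$, the largest of the numbers $w_l(\lambda)$ is at least $\omega_0$ and the second largest is at least $\gamma$. Then, for every $r\in\R$,
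\[
\bigl|\{|u|\leq2:\ |G(u)|\leq2\delta,\ \bigl||u|^2-r\bigr|\leq\delta\}\bigr|\lesssim\frac{\delta^2\log^2(1/\delta)}{(\omega_0\gamma)^{1/2}}.
\]
\end{lemma}

\begin{proof}
Majorize the indicator function of the set by $e^{-|u|^2}\psi(G/\delta)\,\psi((|u|^2-r)/\delta)$, where $\psi\geq0$ and $\widehat\psi$ has compact support. For real $\theta$ and $h$,
\[
\Bigl|\int_\R e^{-u^2+i(\theta u^2+hu)}\,du\Bigr|=\frac{\sqrt\pi}{(1+\theta^2)^{1/4}}\,e^{-h^2/(4(1+\theta^2))}\lesssim(1+|\theta|+|h|)^{-1/2}.
\]
By Fourier inversion, the measure of the set is therefore
\[
\lesssim\delta^2\iint_{|s|,|\tau|\lesssim1/\delta}\ \prod_{l=1}^j\bigl(1+|\tau|\,w_l(s/\tau)\bigr)^{-1/2}\,ds\,d\tau.
\]
The two factors with the largest $w_l$ have product at most $(1+|\tau|\sqrt{\omega_0\gamma})^{-1}$. At least two other factors remain, and their product is at most $\sum_l(1+|\tau\alpha_l-s|)^{-1}$. Integrate first in $s$ and then in $\tau$.
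\end{proof}

\begin{lemma}\label{lem:base}
We have $\mathsf S_{m+2}(\delta)\lesssim\delta^2\log^2(1/\delta)$ and $\mathsf S_{m+1}(\delta)\lesssim\delta^{3/2}\log^2(1/\delta)$.
\end{lemma}

\begin{proof}
We first deduce the second estimate from the first. Given $S\subset\R^{m+1}$, add a variable $v_{m+2}=1+h$. Let $Y_{m+2}=(1+\frac h2,0,\dots,0)$, and append the coordinate $1-\frac h2$ to $Z$. Then $Q_{m+2}=h^2/4$, and $|\bm Y|^2$ increases by $2+h^2/2$. So $S\times\{|h|\leq\delta^{1/2}\}$ lies in a set of the form \eqref{def:S} in $m+2$ variables, with tolerance $2\delta$ and with $c+2$ in place of $c$.

Now let $j=m+2\geq4$ and $S\neq\emptyset$. By appending a tiny multiple of $v$ to $Z$, we may assume that $\bm Y$ is injective. Choose affine coordinates $u$, with $v=Mu+v^0$, in which $|\bm Y|^2=|u|^2+\text{const}$. In these coordinates, $Y_i=L_iu+p_i$ with $\|L_i\|\leq1$ and $|p_i|\leq\sqrt2$. The set $S$ becomes a set
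\[
S'\subset\{|u|\leq2:\bigl||u|^2-r\bigr|\leq\delta\}
\]
for some $r$, and $|S|=|\det M|\,|S'|$. If $M_i$ denotes the $i$th row of $M$, then
\[
Q_i=\langle H_iu,u\rangle+b_i\cdot u+\text{const},\qquad H_i=L_i^TL_i,\qquad M_i=2L_i^Tp_i-b_i.
\]
Each $H_i$ is positive semidefinite, and its kernel has dimension at least $2$.

Any two points of $S$ satisfy $|v-v'|\leq3|u-u'|+2j\delta$. If two singular values of $M$ exceed $6$, it follows that $S$ meets every translate of a certain $2$-plane in a set of diameter $O(\delta)$. In that case $|S|\lesssim\delta^2$. We may therefore assume that at most one singular value exceeds $6$.

Relabel so that $\omega:=\|H_1\|+|b_1|$ is the largest of the numbers $\|H_i\|+|b_i|$. Then $|M_i|\lesssim\omega^{1/2}+\omega$ for all $i$. By considering $\omega\leq1$ and $\omega>1$ separately, we get
\begin{equation}\label{eq:detM}
|\det M|\lesssim\omega.
\end{equation}
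Let $C_1$ be a large dimensional constant.

\medskip
\emph{Case 1: $|b_1|\geq C_1\|H_1\|$.} Rotate so that $b_1$ points along the last axis, and write $u=(u',u_j)$. On $B(0,10)$, the function $Q_1/|b_1|$ differs from $u_j+\text{const}$ by $O(1/C_1)$ in $C^2$. So each level set of $Q_1$ meets $B(0,2)$ inside a graph $u_j=g(u')$, $|u'|\leq2$, with $|g|\leq3$ and $\|\nabla^2g\|\lesssim1/C_1$.

The function $\Phi(u')=|u'|^2+g(u')^2$ has Hessian at least the identity. In polar coordinates $(\varrho,\vartheta)$ about its minimum point on $\{|u'|\leq2\}$, we have $\partial_\varrho\Phi\geq\varrho$. Since $j-1\geq2$, this gives $|\{|\Phi-r|\leq\delta\}|\lesssim\delta$. Integrating over the level sets yields $|S'|\lesssim\delta^2/|b_1|\approx\delta^2/\omega$, and \eqref{eq:detM} finishes this case.

\medskip
\emph{Case 2: $|b_1|<C_1\|H_1\|$.} Now $\omega\approx\|H_1\|\leq1$. Hence $|M_i|\lesssim\omega^{1/2}\lesssim1$, and $|\det M|\lesssim|M_1\wedge M_2|$. Choose $\theta=\|H_1\|/(10\omega)\approx1$, and consider
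\[
G_0=Q_1,\qquad G_1=Q_1+\theta Q_2.
\]
Both are at most $2\delta$ in absolute value on $S'$. For both, $\alpha_1\geq\|H_1\|$, while the two smallest eigenvalues lie in $[0,\|H_1\|/10]$. In particular, $\max_lw_l(\lambda)\gtrsim\omega$ for all $\lambda$.

For each of $G_0$ and $G_1$, take the minimum over $\lambda$ of the second largest $w_l(\lambda)$. Let $\gamma$ be the larger of these two minima. By Lemma \ref{lem:pencil}, it suffices to show that
\begin{equation}\label{eq:wedge}
|M_1\wedge M_2|\lesssim(\omega\gamma)^{1/2}.
\end{equation}
Since $M$ is invertible, this will also show that $\gamma>0$.

Estimate \eqref{eq:wedge} is clear if $\gamma\geq\|H_1\|/10$, so assume the opposite. For each of $G_0$ and $G_1$, there is $\lambda$ such that $w_l(\lambda)\leq\gamma$ for all but one index $l$. One of the two smallest eigenvalues is not the exception, so $\lambda\leq\|H_1\|/5$. The exceptional index is therefore $l=1$. Thus, for both polynomials,
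\begin{equation}\label{eq:rankone}
\alpha_2-\alpha_j\leq2\gamma,\qquad|b^{(l)}|\leq\gamma\quad\text{for }l\geq2.
\end{equation}

For $G_0$ we have $\alpha_j=0$. If $e_1$ is the top eigenvector of $H_1$, then \eqref{eq:rankone} gives $H_1\leq2\gamma$ on $e_1^\perp$, and $b_1=b_1^{(1)}e_1+O(\gamma)$ with $|b_1^{(1)}|\leq\omega$.

For $G_1$, testing on a unit vector in $\ker H_2\cap e_1^\perp$ shows that $\alpha_j\leq2\gamma$. Hence $\alpha_2\leq4\gamma$. Let $e$ be the top eigenvector of $H_1+\theta H_2$, and let $\xi\perp e$ be a unit vector. Then
\[
|L_1\xi|^2+\theta|L_2\xi|^2\leq4\gamma,\qquad|(b_1+\theta b_2)\cdot\xi|\lesssim\gamma.
\]
The first inequality implies $\|H_1\|(e_1\cdot\xi)^2\leq4\gamma$, and so $|b_1\cdot\xi|\lesssim\gamma^{1/2}$. The second then gives $|b_2\cdot\xi|\lesssim\gamma^{1/2}$. Therefore $M_1$ and $M_2$ lie within $O(\gamma^{1/2})$ of the line $\R e$. Their lengths are $O(\omega^{1/2})$, and \eqref{eq:wedge} follows.
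\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sublevel}]
Write $\beta_j=\beta(m,j+1)$. Lemma \ref{lem:recursion} gives $\mathsf S_1\lesssim\delta^{1/2}$, and $\mathsf S_j\lesssim\delta$ for $j\geq2$. This settles $j\leq m$. Lemma \ref{lem:base} settles the next two cases, since $\beta_{m+1}=\frac32$ and $\beta_{m+2}=2$.

Let $j\geq m+3$. The sequence $\beta_j$ is nondecreasing, with $\beta_j\leq\beta_{j-1}+\frac12$ and $\beta_j=\beta_{j-m-1}+1$. Hence $\beta_j\leq\min\{1,d/2\}+\beta_{j-d}$ for $1\leq d\leq m+1$. We conclude by induction, using Lemma \ref{lem:recursion}.
\end{proof}

We now translate Theorem \ref{thm:sublevel} into a bound for $V(\Theta)$.

\begin{proposition}\label{prop:volume}
Let $\Theta\supset B^{n+k}(0,\delta)$ be a body. Suppose that $|a\cdot v|\lesssim\delta$ on $P_x\Theta$ for some $x\in B^n(0,5)$ and some $a\in[\frac14,1]^k$. Then
\[
V(\Theta)\,|P_x\Theta|\lesssim\delta^{\beta-k+1-\epsilon}\,|\Theta|.
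\]
\end{proposition}

\begin{proof}
The affine map $(y,v)\mapsto(y-x,P_x(y,v)+v_0(x))$ preserves volume and sends $\sq y$ to $\sq{y-x}$. Its linear part fixes $\{0\}\times\R^k$ pointwise. So we may assume that $x=0$, that $y$ ranges over $B^n(0,6)$, and that $\Theta\supset\{0\}\times B^k(0,\delta)$.

Completing the square in the quadratic form that defines $\Theta$, we find a linear map $L:\R^k\to\R^n$ and a body $\Theta_0\subset\R^n$ such that
\[
\Theta\subset\{(y,v):v\in P_0\Theta,\ y-Lv\in\Theta_0\},\qquad|\Theta_0|\,|P_0\Theta|\approx|\Theta|.
\]
Fix $z$. If $\sq y\in z+\Theta$ and $|v-v_0(y)|\leq\delta$, then $(y,v)\in z+2\Theta$. Changing variables to $e=y-Lv$, we obtain
\[
\delta^k\,|\{y:\sq y\in z+\Theta\}|\lesssim\int_{e^0+2\Theta_0}|S_e|\,de
\]
for some $e^0\in\R^n$. Here $S_e$ is the set of $v$ in a fixed ball of $\R^k$ such that
\[
\bigl|v_i-|(Lv+e)_i|^2\bigr|\leq\delta\quad\text{for all }i,
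\]
and such that $a\cdot v$ lies in a fixed interval of length $O(\delta)$.

Take $a_iv_i$ as new variables, and put $Y_i=\sqrt{a_i}\,(Lv+e)_i$. On each slice $a\cdot v=c$ of $S_e$ we have $\sum_{i\leq k}|Y_i|^2=c+O(\delta)$. Using the first $k-1$ variables as coordinates, the slice lies in a set of the form \eqref{def:S}, with $j=k-1$, $Z=Y_k$ and tolerance $O(\delta)$. Note that $n_i\leq m$ for $i\leq k-1$. Theorem \ref{thm:sublevel} gives $|S_e|\lesssim\delta^{1+\beta-\epsilon}$, and the proposition follows.
\end{proof}

\section{Maximal Estimates at a Single Scale}\label{sec:proof}

In this section we prove Theorem \ref{thm:single} and Theorem \ref{thm:main}(1). We begin with the sampling lemma. For points $w_1,\dots,w_k$ of a Euclidean space, let
\[
\Pi(w_1,\dots,w_k)=\Bigl\{w_1+\sum_{l=2}^k\theta_l(w_l-w_1):|\theta_l|\leq1\Bigr\}.
\]

\begin{lemma}\label{lem:sampling}
Let $\nu$ be a Borel probability measure on $\R^{k-1}$, and let $0<\theta<1$. The set of $k$-tuples with $\nu(\Pi(w_1,\dots,w_k))\geq1-\theta$ has $\nu^k$-measure $\gtrsim\theta^k\log^{-k}(2/\theta)$.
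\end{lemma}

\begin{proof}
Among any $N\geq k$ points of $\R^{k-1}$, there are $k$ whose parallelepiped $\Pi$ contains all the others. To see this, choose a simplex of largest volume in the affine span of the points, apply Cramer's rule, and add further points if fewer than $k$ were used.

Draw $N$ points independently according to $\nu$, and let $P$ be the measure to be estimated. A union bound over ordered $k$-tuples of distinct indices gives
\[
1\leq N^k\int\nu(\Pi)^{N-k}\,d\nu^k\leq N^k\bigl(P+(1-\theta)^{N-k}\bigr).
\]
We can choose $N\approx\theta^{-1}\log(2/\theta)$ so that $N^k(1-\theta)^{N-k}\leq\frac12$. Then $P\geq\frac12N^{-k}$.
\end{proof}

Let $F\subset B^n(0,1)$ be a Borel set and $\alpha>0$, and put
\[
X=\{x\in B^n(0,5):T1_F(x)>\alpha\}.
\]

\begin{theorem}\label{thm:restricted}
For $k\geq2$,
\[
\alpha^{k+2}\,|X|\lesssim R^{-\kappa+C\epsilon}\,|F|^{k+1}.
\]
\end{theorem}

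\begin{proof}
We may assume that $\alpha\geq R^{-n}|F|$, since otherwise the estimate follows from $|X|,|F|\lesssim1$ and $\kappa\leq n$. For each $x\in X$, choose $a=a(x)$ measurably with $|T_a1_F(x)|>\alpha$. Let
\[
F_x=\{y\in F:|a\cdot v_x(y)-1|\leq\delta\},\qquad c_0=\frac1{4\|\phi\|_{L^\infty}}.
\]
As $R\delta=R^\epsilon$ and $\phi$ is a Schwartz function, the set $F\setminus F_x$ contributes at most $\alpha/4$ to the integral defining $T_a1_F(x)$, even with absolute values inside. It follows that $|F_x|\geq3c_0\alpha$. It also follows that
\begin{equation}\label{eq:robust}
|T_a(g1_F)(x)|\geq\alpha/2\quad\text{whenever }0\leq g\leq1\text{ and }|\{y\in F_x:g(y)\neq1\}|\leq c_0\alpha.
\end{equation}

\medskip
\emph{Step 1: each center has many good tuples.} Let $w(y)$ be the orthogonal projection of $v_x(y)$ onto $a^\perp\cong\R^{k-1}$. Call $\bm y=(y^1,\dots,y^k)\in F_x^k$ \emph{good for $x$} if
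\[
\bigl|\{y\in F_x:w(y)\notin\Pi(w(y^1),\dots,w(y^k))\}\bigr|\leq c_0\alpha.
\]
Apply Lemma \ref{lem:sampling} to the image under $w$ of normalized Lebesgue measure on $F_x$, with $\theta=c_0\alpha/|F_x|$. Since $c_0R^{-n}\leq\theta\leq\frac13$, the good tuples have measure $\gtrsim\alpha^k(\log R)^{-k}$. Let $X(\bm y)$ be the set of $x\in X$ for which $\bm y$ is good. By Fubini's theorem,
\begin{equation}\label{eq:fubini}
\alpha^k\,|X|\lesssim(\log R)^k\int_{F^k}|X(\bm y)|\,d\bm y.
\end{equation}

\medskip
\emph{Step 2: each tuple is good for few centers.} Fix $\bm y$, and define the body
\[
\Theta=\Bigl\{\sum_{l=2}^k\theta_l\bigl(\sq{y^l}-\sq{y^1}\bigr)+\delta z:\ z\in\R^{n+k},\ |\theta|^2+|z|^2\leq1\Bigr\}.
\]
The point is that $\Theta$ does not depend on $x$. Let $x\in X(\bm y)$ and $\mc V=P_x\Theta$. Then $\mc V$ contains $B^k(0,\delta)$ and the vectors
\[
P_x\bigl(\sq{y^l}-\sq{y^1}\bigr)=v_x(y^l)-v_x(y^1).
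\]
Since all $y^l$ lie in $F_x$, we have $h=\sup_{v\in\mc V}a\cdot v\approx\delta$.

Suppose that $y\in F_x$ and $w(y)\in\Pi(w(y^1),\dots,w(y^k))$. On $F_x$, the component of $v_x$ along $a$ is constant up to $O(\delta)$. Hence
\[
v_x(y)-v_x(y^1)=\sum_{l=2}^k\theta_l\bigl(v_x(y^l)-v_x(y^1)\bigr)+O(\delta),\qquad|\theta_l|\leq1,
\]
and this vector lies in $C_0\mc V$. Thus \eqref{eq:robust} applies to $g(y)=\eta_{\mc V}(v_x(y)-v_x(y^1))$.

We now use Lemma \ref{lem:pointwise}. Its error term can be absorbed, because $\alpha\geq R^{-n}|F|$. Moreover, $s\in\mc V^*$ if and only if $\zeta(x,s)\in\Theta^*$. We obtain
\[
\alpha^2\lesssim|P_x\Theta|\int_{\Sigma_R}\bigl(1_{CR^\epsilon\Theta^*}\,|\mc E1_F|^2\bigr)(\zeta(x,s))\,ds.
\]
By Proposition \ref{prop:volume},
\[
|P_x\Theta|\lesssim R^{k-1-\beta+\epsilon}\frac{|\Theta|}{V(\Theta)}\qquad\text{for all }x\in X(\bm y).
\]
Integrate over $X(\bm y)$ using \eqref{eq:jacobian}, and apply Lemma \ref{lem:plancherel} to the body $(CR^\epsilon)^{-1}\Theta$. This gives
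\[
\alpha^2\,|X(\bm y)|\lesssim R^{k-1-\beta-n+\epsilon}\frac{|\Theta|}{V(\Theta)}\int_{CR^\epsilon\Theta^*}|\mc E1_F|^2\,d\zeta\lesssim R^{-\kappa+C\epsilon}\,|F|.
\]
Inserting this into \eqref{eq:fubini} proves the theorem.
\end{proof}

Theorem \ref{thm:restricted} is sufficient for our purposes when $\kappa\geq k+2$. This always holds for $k\geq3$, since then $n\geq2k$ and $\beta\geq1$. For $k=2$ we have $\kappa=n-\frac12$, so the case $\R^2\times\R^2$ is missed. It is covered by the following estimate, which we prove in Appendix \ref{app:two}.

\begin{proposition}\label{prop:two}
If $k=2$, then
\[
\alpha^{7/2}\,|X|^{3/2}\lesssim R^{-\kappa+C\epsilon}\,|F|^{5/2}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:single}]
Let $q=k+2$ if $k\geq3$, and let $q=\frac72$ if $k=2$. In both cases $q\leq\kappa$. Since $|X|\lesssim1$, Theorem \ref{thm:restricted} and Proposition \ref{prop:two} give
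\[
\alpha\,|X|^{1-1/q}\lesssim R^{-\kappa/q+C\epsilon}\,|F|^{1-1/q}.
\]
Trivially, $\alpha|X|\lesssim|F|$. The geometric mean of these two bounds, with weights $q/\kappa$ and $1-q/\kappa$, is
\[
\alpha\,|X|^{1/p_c}\lesssim R^{-1+C\epsilon}\,|F|^{1/p_c}.
\]
On the other hand, Corollary \ref{cor:L2} shows that the $L^2$ norm of $T$ is $O(R^{-(n-k+1)/2})=O(R^{-3/2})$. The Marcinkiewicz interpolation theorem, with $\epsilon$ small in terms of $p$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
By Theorem \ref{thm:single} and Proposition \ref{prop:scales} below, $\mc M$ is bounded on $L^p$ for $p_c<p<2$. Interpolation with $L^\infty$ gives the remaining exponents.
\end{proof}

\section{Sharpness}\label{sec:sharp}

In this section we prove Theorem \ref{thm:main}(2). We first record how a set that lies near many ellipsoids produces a counterexample, including at the endpoint.

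\begin{lemma}\label{lem:example}
Let $\Gamma_\delta$, $0<\delta<1$, be uniformly bounded sets that increase with $\delta$. Let $F_\delta$ be the open $\delta$-neighborhood of $\Gamma_\delta$, and suppose that $|F_\delta|\approx\delta^\tau$ for some $\tau>1$. Suppose that for every $x$ in a nonempty open set there are $a\in(0,\infty)^k$ and $c>0$, independent of $\delta$, such that
\[
a\cdot v_x(y)=c+O_x(\delta)\qquad\text{for all }y\in\Gamma_\delta.
\]
Then $\mc M$ is unbounded on $L^p$ for $1\leq p\leq\frac\tau{\tau-1}$.
\end{lemma}

\begin{proof}
Fix such an $x$, and let $t_i=(c/a_i)^{1/2}$. For small $\delta$, radial projection from $x$ onto the ellipsoid $\{a\cdot v_x=c\}$ moves each point of $F_\delta$ by $O_x(\delta)$. The image therefore lies in $F_{C\delta}$ for some $C=C(x)$, and it has surface measure $\gtrsim_x|F_\delta|/\delta$. Hence $\mc A_t1_{F_\delta}(x)\gtrsim_x\delta^{\tau-1}$ for all small $\delta$. The function
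\[
f=\sum_{l\geq1}l^{-1}\,2^{l(\tau-1)}\,1_{F_{2^{-l}}}
\]
thus satisfies $\mc A_tf(x)=\infty$. Since the sets are nested,
\[
\|f\|_{L^p}^p\lesssim\sum_{l\geq1}l^{-p}\,2^{l((\tau-1)p-\tau)}<\infty.
\]
Finally, $f$ is lower semicontinuous, so it is an increasing limit of nonnegative functions in $C_c(\R^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $m=n_1$. For $d\leq m$, we identify $\R^d$ with the span of the first $d$ coordinates in any of the factors. We will apply Lemma \ref{lem:example} with $\tau=n-k+1+\beta(m,k)$.

Consider a group $g$ of $d_g+1$ factors, where $1\leq d_g\leq m$. For $i\in g$, let $x_i'$ be the projection of $x_i$ to $\R^{d_g}$. The condition that the origin be interior to the simplex with vertices $x_i'$, $i\in g$, defines a nonempty open set. On this set, let $a_i>0$ be the barycentric coordinates of the origin. Then
\begin{equation}\label{eq:barycentric}
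\sum_{i\in g}a_i|z_g-x_i|^2=|z_g|^2+\sum_{i\in g}a_i|x_i|^2\qquad\text{for all }z_g\in\R^{d_g}.
\end{equation}

\emph{The case $k=2$.} Take one group with $d_g=1$, and let $\Gamma_\delta=\{(z,z):z\in\R,\ |z|\leq\delta^{1/2}\}$. By \eqref{eq:barycentric}, the lemma applies with $\tau=n-\frac12$.

\emph{The case $k\geq3$ and $k\not\equiv1\pmod{m+1}$.} Divide the factors into $r=\lceil\frac k{m+1}\rceil$ groups, each of size between $2$ and $m+1$. The vector $z=(z_g)_g$ ranges over $\R^{k-r}$. Let
\[
\Gamma_\delta=\{y:\ y_i=z_g\text{ for all }g\text{ and all }i\in g,\ \ |z|=1\}.
\]
This is a smooth compact manifold of dimension $k-r-1$. Summing \eqref{eq:barycentric} over $g$ shows that $a\cdot v_x$ is constant on it. So the lemma applies with $\tau=n-k+1+r$.

\emph{The case $k=r(m+1)+1$ with $r\geq1$.} Divide the first $k-1$ factors into $r$ groups of size $m+1$, so that $z\in\R^{k-1-r}$. Let
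\[
\Gamma_\delta=\{y:\ y_i=z_g\text{ for all }g\text{ and all }i\in g,\ \ y_k=h\in\R,\ \ |z|^2=1+h,\ \ |h|\leq\tfrac12\delta^{1/2}\}.
\]
Assume also that the first coordinate $x_k'$ of $x_k$ is positive, and take $a_k=1/(2x_k')$. On $\Gamma_\delta$,
\[
a\cdot v_x(y)=|z|^2-h+a_kh^2+\sum_{i=1}^ka_i|x_i|^2=\text{const}+O_x(\delta).
\]
The set $\Gamma_\delta$ is a band of width about $\delta^{1/2}$ in a manifold of dimension $k-1-r$. So the lemma applies with $\tau=n-k+1+r+\frac12$.
\end{proof}

\appendix

\section{The Two-Parameter Estimate}\label{app:two}

In this appendix $k=2$, and we keep the notation of Section \ref{sec:proof}. Three points now impose one more condition than there are parameters, and the next lemma quantifies this.

\begin{lemma}\label{lem:three}
Let $y^1,y^2,y^3\in B^n(0,1)$ have mutual distances at least $\rho$, where $\rho^2\geq\delta$. Let $X'$ be the set of $x\in B^n(0,5)$ for which some $a\in[\frac14,1]^2$ satisfies $|a\cdot v_x(y^l)-1|\leq\delta$ for $l=1,2,3$. Then $|X'|\lesssim\delta/\rho^2$.
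\end{lemma}

\begin{proof}
Assume that $d=|y^2-y^1|$ is the largest of the three distances. Put $\Delta_l=\sq{y^l}-\sq{y^1}$, so that $|\Delta_l|\lesssim d$. We claim that $\sq{y^3}$ is at distance $\gtrsim\rho^2$ from the line through $\sq{y^1}$ and $\sq{y^2}$.

Suppose that it is at distance $\gamma\leq\rho/2$ from the point $(y,v)=\sq{y^1}+\theta\Delta_2$. Then $|\theta|d\geq\rho/2$ and $|1-\theta|d\geq\rho/2$. Also,
\[
|\theta(1-\theta)|\,d^2=\bigl|v_1+v_2-|y|^2\bigr|\lesssim\gamma,
\]
since $v_1+v_2-|y|^2$ vanishes at $\sq{y^3}$. This proves the claim, and hence $|\Delta_2\wedge\Delta_3|\gtrsim d\rho^2$.

It follows that the set
\[
D=\{\zeta\in\R^{n+2}:|\zeta|\leq C,\ |\zeta\cdot\Delta_2|\leq C\delta,\ |\zeta\cdot\Delta_3|\leq C\delta\}
\]
has measure $\lesssim\delta^2/(d\rho^2)$. If $x\in X'$ and $C$ is large, then $\zeta(x,\lambda a+s')\in D$ whenever $1\leq\lambda\leq2$ and $|s'|\leq\delta/(8d)$. These vectors $s=\lambda a+s'$ fill a subset of $[\frac18,3]^2$ of measure $\gtrsim\delta/d$. On this square, $d\zeta\approx dx\,ds$. Therefore $|X'|\,\delta/d\lesssim|D|$.
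\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two}]
As before, we may assume that $R^{-n}|F|\leq\alpha\lesssim|F|$, and we define $a(x)$, $F_x$ and $c_0$ as in the proof of Theorem \ref{thm:restricted}. We claim that, for every $\rho>0$,
\begin{equation}\label{eq:broadnarrow}
|X|\lesssim\frac{\rho\,R^{1-n}|F|}{\alpha^2}+\frac{\delta\,|F|^3}{\rho^2\alpha^3}.
\end{equation}
For $\rho\geq1$ this follows from Corollary \ref{cor:L2}. For $\rho^2\leq\delta$ it is trivial, because the second term is then $\gtrsim1$.

In the remaining range, tile $\R^n$ by cubes $Q$ of side $\rho$. Call $x\in X$ \emph{narrow} if two balls of radius $\rho$ cover $F_x$, except for a set of measure at most $c_0\alpha$. Only $O(1)$ cubes meet these balls. So \eqref{eq:robust} gives $T1_{F\cap Q}(x)\gtrsim\alpha$ for some $Q$. By Corollary \ref{cor:L2}, the narrow points have measure
\[
\lesssim\alpha^{-2}\sum_Q\|T1_{F\cap Q}\|_{L^2(B^n(0,5))}^2\lesssim\alpha^{-2}\rho\,R^{1-n}|F|.
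\]

If $x$ is not narrow, we choose three points of $F_x$ one after another, each at distance at least $\rho$ from the earlier ones. The resulting triples have measure at least $(c_0\alpha)^3$. By Fubini's theorem and Lemma \ref{lem:three}, such $x$ have measure $\lesssim\alpha^{-3}|F|^3\delta\rho^{-2}$. This proves \eqref{eq:broadnarrow}.

Taking $\rho^3=R^{n-2}|F|^2/\alpha$, we get
\[
|X|\lesssim R^{(1-2n)/3+\epsilon}\,|F|^{5/3}\,\alpha^{-7/3}.
\]
Raise this to the power $\frac32$, and recall that $\kappa=n-\frac12$.
\end{proof}

\section{From One Scale to All Scales}\label{app:scales}

The following argument is standard in outline; compare \cite{NSW78,RS92,LLO25}. We include it because the assumption $n_i\geq2$ makes the low frequencies particularly simple.

\begin{proposition}\label{prop:scales}
Let $1<p<2$ and $n_1\geq2$. If the conclusion of Theorem \ref{thm:single} holds for $p$, then $\mc M$ is bounded on $L^p(\R^n)$.
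\end{proposition}

\begin{proof}
Let $\chi$ be a smooth radial function supported in $\frac12\leq|y|\leq2$ and equal to $1$ near $S^{n-1}$. Set
\[
K_1(y)=\chi(y)\,\phi_0(|y|^2-1),\qquad K_R(y)=\chi(y)\,R\,\phi\bigl(R(|y|^2-1)\bigr)\quad(R=2,4,8,\dots).
\]
Then $\sum_RK_R$ converges weakly to a positive multiple of $\sigma$. Let $K_{R,t}$ be the $L^1$-normalized dilate of $K_R$ by $t$. For $\bm j\in\Z^k$, let $I_{\bm j}=\prod_i[2^{j_i},2^{j_i+1}]$, and define
\[
\mc M^{\bm j}g=\sup_{t\in I_{\bm j}}|\mc A_tg|,\qquad
\mc M_R^{\bm j}g=\sup_{t\in I_{\bm j}}|K_{R,t}*g|.
\]
If $g$ is supported in $B^n(0,1)$ and $R\geq2$, then $\mc M_R^{\bm0}g$ is supported in $B^n(0,5)$ and is $\lesssim R\,Tg+R^{-1}\|g\|_{L^1}$. Summing over unit balls and rescaling, we find $\epsilon_0>0$ such that
\begin{equation}\label{eq:local}
\|\mc M_R^{\bm j}g\|_{L^p}\lesssim R^{-\epsilon_0}\|g\|_{L^p}\qquad\text{for all }\bm j,\ R\text{ and }g.
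\end{equation}

Fix a finite set $\mc J\subset\Z^k$, and let $B$ be the $L^p$ norm of $\sup_{\bm j\in\mc J}\mc M^{\bm j}$. It is finite by \eqref{eq:local}. We must bound it independently of $\mc J$.

The function $|K_R|$ is radial and has integral $O(1)$. Hence $|K_{R,t}*g|\lesssim\sup_{1/2\leq r\leq2}\mc A_{rt}|g|$. By scaling, every translate of $\mc J$ gives the same constant $B$. It follows that
\[
\Bigl\|\sup_{\bm j\in\mc J}\mc M_R^{\bm j}g_{\bm j}\Bigr\|_{L^p}\lesssim B\,\Bigl\|\sup_{\bm j\in\mc J}|g_{\bm j}|\Bigr\|_{L^p}.
\]
Estimate \eqref{eq:local} gives the corresponding bound on $L^p(\ell^p)$, with constant $R^{-\epsilon_0}$. Interpolation yields
\begin{equation}\label{eq:vector}
\Bigl\|\Bigl(\sum_{\bm j\in\mc J}|\mc M_R^{\bm j}g_{\bm j}|^2\Bigr)^{1/2}\Bigr\|_{L^p}\lesssim R^{-\epsilon_0p/2}\,B^{1-p/2}\,\Bigl\|\Bigl(\sum_{\bm j\in\mc J}|g_{\bm j}|^2\Bigr)^{1/2}\Bigr\|_{L^p}.
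\end{equation}

Let $S^i_l$ denote convolution in the $i$th factor with the dilate, at scale $2^l$, of a fixed $C_c^\infty$ function of integral one. Let $\mc H$ be the composition of the Hardy--Littlewood maximal operators of the $k$ factors. Since $n_i\geq2$, the projection of $\sigma$ along $\R^{n_i}$ has bounded density, namely a multiple of $(1-|y'|^2)_+^{(n_i-2)/2}$. Therefore $\mc M^{\bm j}S^i_{j_i}g\lesssim\mc Hg$. Also, $\mc M_1^{\bm j}g\lesssim\mc Hg$. Expanding the product $\prod_i(I-S^i_{j_i})$, we obtain
\[
\mc M^{\bm j}f\lesssim\mc H^2f+\sum_{R\geq2}\mc M_R^{\bm j}\prod_{i=1}^k(I-S^i_{j_i})f.
\]

For $R=2^L$, write
\[
I-S^i_{j_i}=(I-S^i_{j_i-3L})+\sum_{l=0}^{3L-1}D^i_{j_i-l},\qquad D^i_l=S^i_{l-1}-S^i_l.
\]
Since $|\nabla K_R|\lesssim R^2$, we have $\mc M_R^{\bm j}(I-S^i_{j_i-3L})g\lesssim R^{-1}\mc Hg$. With $D_{\bm j}=\prod_iD^i_{j_i}$, this gives
\[
\mc M^{\bm j}f\lesssim\mc H^2f+\sum_{L\geq1}\ \sum_{\bm l\in\{0,\dots,3L-1\}^k}\mc M_{2^L}^{\bm j}D_{\bm j-\bm l}f.
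\]
Take the supremum over $\bm j\in\mc J$. Then apply \eqref{eq:vector} and the product Littlewood--Paley inequality $\|(\sum_{\bm j}|D_{\bm j}f|^2)^{1/2}\|_{L^p}\lesssim\|f\|_{L^p}$. We conclude that
\[
B\lesssim1+B^{1-p/2}\sum_{L\geq1}L^k\,2^{-\epsilon_0pL/2}.
\]
Hence $B\lesssim1$, and the proposition follows by monotone convergence.
\end{proof}

\end{document}
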